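\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\kb}{{\bar k}}

\title[Hodge structures and $p$-adic comparison]{Hodge structures and $p$-adic comparison for intersection cohomology}
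\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a de Rham $p$-adic local system on an algebraic variety whose filtered connection underlies a complex variation of Hodge structure. We show that Fontaine's filtration on its intersection cohomology is Saito's Hodge filtration, and that the weight filtration on its ordinary cohomology comes from Galois subrepresentations. For every Shimura variety and every algebraic coefficient system, this determines the Hodge--Tate weights of the intersection cohomology of the minimal compactification, and of the weight-graded pieces of the ordinary cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lan, Liu, and Zhu \cite{LLZ} proved the de Rham comparison for cohomology with partial compact support. They deduced a description of the Hodge--Tate weights of the intersection cohomology of a Shimura variety when the coefficients have regular highest weight, and closed their paper with the problem of going beyond that case. Regularity makes the intersection cohomology equal to the interior cohomology. It excludes constant coefficients and the contributions of the residual spectrum. We remove this assumption by means of the following general result (see Notation and conventions):

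\begin{thm}\label{thm-main}
Let $X$ be a projective variety over a finite extension $k$ of $\bQ_p$, let $U\subset X$ be a smooth dense open subvariety, and let $\bL$ be a de Rham local system on $U$. Let $\bV$ be the complex local system of horizontal sections of $D^{\mathrm{alg}}_\dR(\bL)\otimes_{k,\iota}\bC$.
\begin{enumerate}
\item The representations $\IH^i(X_\kb,\bL)$ and $H^i(U_\kb,\bL)$ are de Rham, and there are canonical isomorphisms
\begin{align}
\bD\bigl(\IH^i(X_\kb,\bL)\bigr)&\cong \IH^i(X(\bC),\bV),\label{eq-IH}\\
\bD\bigl(H^i(U_\kb,\bL)\bigr)&\cong H^i(U(\bC),\bV).\label{eq-H}
\end{align}
They are functorial in $\bL$, and commute with pullback along finite surjections $X'\to X$ that are \'etale over $U$.
\end{enumerate}
Suppose moreover that $\bV$, with the filtration coming from $D^{\mathrm{alg}}_\dR(\bL)$, underlies a polarizable complex variation of Hodge structure. Then:
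\begin{enumerate}
\setcounter{enumi}{1}
\item Both isomorphisms carry Fontaine's filtration to Saito's Hodge filtration.
\item There is a unique filtration $W_\bullet$ of $H^i(U_\kb,\bL)$ by $\Gal(\kb/k)$-stable subspaces that \eqref{eq-H} carries to the weight filtration of $H^i(U(\bC),\bV)$.
\end{enumerate}
\end{thm}

We do not assume that $\bL$ is of geometric origin, so we cannot realize its intersection cohomology inside the cohomology of a smooth projective variety. Instead we write down a finite complex that computes it. The terms of this complex are generalized interior cohomology groups in the sense of \cite[Sec.~4.5]{LLZ}, all in the middle degree. The same complex can be formed in Galois representations and in mixed Hodge structures, and morphisms in both categories are strict. Hence it is enough to compare the filtrations term by term.

By \cite[Thm.~5.3.1]{DLLZ}, the additional hypothesis holds for the automorphic local systems on all Shimura varieties, including the exceptional ones. We obtain the following (see Section \ref{sec-Sh} for the notation and for more complete statements):

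\begin{thm}\label{thm-intro-Sh}
Let $\Sh_K$ be any Shimura variety of neat level, and let $V\cong V_\lambda^\vee$ for any dominant weight $\lambda$. Then there is a Galois-equivariant and Hecke-equivariant isomorphism
\[
\IH^i(\Sh^{\min}_{K,\kb},V_p)\otimes_{\overline{\bQ}_p}\bC_p\cong
\bigoplus_a \gr_F^a\IH^i(\Sh^{\min}_K(\bC),V_\bC)\otimes_{\bC,\iota^{-1}}\bC_p(-a).
\]
The multiplicity of the Hodge--Tate weight $a$ in the $\pi_f$-multiplicity space is
\[
\sum_{\pi_\infty}\ \sum_{\substack{w\in \mathrm{W}^{M^c}\\ (w\cdot\lambda)(H)=-a}}
m_{\mathrm{disc}}(\pi_\infty\otimes\pi_f)\,
\dim H^{i-l(w)}(\mathfrak p,K_\infty;\pi_\infty\otimes W_{w\cdot\lambda}^\vee).
\]
\end{thm}

The last formula also uses Looijenga's preprint \cite{Loo25}, which identifies Saito's Hodge structure with the one given by $L^2$ harmonic forms. Theorem \ref{thm-main} and the displayed isomorphism do not depend on it.

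Bhatt and Hansen \cite{BH} conjectured that the intersection cohomology of a proper rigid analytic variety is de Rham. Yang \cite{Yang} has proved this, together with a result for local coefficients, and we claim no novelty for the de Rham property in Theorem \ref{thm-main}(1). Bhatt and Lurie have announced a $p$-adic Riemann--Hilbert functor for constructible sheaves. Our contribution is the identification of the Hodge and weight filtrations with those of complex Hodge theory, for coefficients not known to be geometric. The complex that we use is a \v{C}ech version of Beilinson's basic lemma \cite{Bei1}. The idea of reducing Hodge-theoretic questions about perverse sheaves to ordinary cohomology in this way goes back to Nori and to de Cataldo and Migliorini \cite{dCM}.

These results fall short of the conjectures that motivate them. We do not show that automorphic local systems are motivic. Nor do we show that the hypothesis of Theorem \ref{thm-main}(2) holds for every geometric local system over a number field, as is conjectured in \cite{DLLZ}.

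\subsection*{Outline of this paper}
In Section \ref{sec-partial}, we recall the comparison for partial compact support, prove two functorialities, and identify its filtration. In Section \ref{sec-complex}, we construct the complex of generalized interior cohomology groups. In Section \ref{sec-comp}, we prove Theorem \ref{thm-main}. In Section \ref{sec-Sh}, we turn to Shimura varieties.

\subsection*{Notation and conventions}
We fix $\kb=\overline{\bQ}_p$ and an isomorphism $\iota:\kb\to\bC$, which we use to form complex points. Varieties are reduced and of pure dimension, and $d=\dim U$. A de Rham local system is a $\bQ_p$-local system that admits a $\bZ_p$-lattice and is de Rham, and $D^{\mathrm{alg}}_\dR$ is the functor of \cite{DLLZ}. For $j:U\to X$, we put $\IH^i(X,\bL)=H^{i-d}(X,j_{!*}(\bL[d]))$.

For a de Rham representation $M$ of $\Gal(\kb/k)$, we put $\bD(M)=D_\dR(M)\otimes_{k,\iota}\bC$. Subquotients of de Rham representations are de Rham. On such representations, $\bD$ is exact and faithful, and it sends morphisms to strict morphisms \cite{Fon}. The Hodge--Tate weight $a$ has multiplicity $\dim\gr^a\bD(M)$.

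A polarizable complex variation is a direct summand of a real one, and we apply Saito's theory \cite{Sai} in this way. After shifting the conjugate filtration, we may and do assume that such variations have weight zero.

\section{Cohomology with partial compact support}\label{sec-partial}

Until the end of Section \ref{sec-weights}, we assume that all de Rham local systems have unipotent geometric monodromy along the boundary of a normal crossings compactification. This condition does not depend on the compactification. It implies that the associated log connections have nilpotent residues \cite[Thm.~3.2.12]{DLLZ}.

\subsection{The comparison isomorphism}

\begin{defn}
A \emph{frame} is a triple $\fF=(Y,C,N)$, where $Y$ is smooth and projective of dimension $d$ over $k$, and where $C$ and $N$ are divisors with no common component such that $C+N$ is a reduced simple normal crossings divisor. For a local system $\bL$ on $Y-C-N$, we denote by $H^i(\fF,\bL)$ the cohomology on $Y_\kb$ of the complex obtained by extending $\bL$ by $Rj_*$ across $N$ and by $j_!$ across $C$. We define $H^i(\fF,\bV)$ on $Y(\bC)$ in the same way.
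\end{defn}

The order of the extensions does not matter, even if we extend across one component at a time. Indeed, we may check this on $Y(\bC)$. There a local system is locally a successive extension of external products of local systems on discs and punctured discs, and the K\"unneth formula applies.

Let $\bL$ be de Rham, and let $\overline E$ be its filtered log connection on $Y$. The complex
\begin{equation}\label{eq-log}
\overline E(-C)\otimes\Omega_Y^\bullet(\log(C+N))
\end{equation}
computes $H^i(\fF,\bV)$ after base change to $\bC$ \cite[Sec.~2.11 and Cor.~2.12]{EV}. With this identification, the results of \cite[Secs.~3.1, 4.4, and 5]{LLZ} read as follows:

\begin{thm}[Lan--Liu--Zhu]\label{thm-LLZ}
The representation $H^i(\fF,\bL)$ is de Rham, and there is an isomorphism
\[
c_\fF:\bD\bigl(H^i(\fF,\bL)\bigr)\to H^i(\fF,\bV),
\]
functorial in $\bL$, which carries Fontaine's filtration to the filtration induced by \eqref{eq-log}. These isomorphisms are compatible with the perfect Poincar\'e pairings between $H^i((Y,C,N),\bL)$ and $H^{2d-i}((Y,N,C),\bL^\vee(d))$.
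\end{thm}

\subsection{Functoriality}

\begin{lem}\label{lem-funct}
The isomorphisms $c_\fF$ commute with the following maps.
\begin{enumerate}
\item The pullback $H^i((Y,C,N),\bL)\to H^i((Y',C',N'),g^*\bL)$, for a morphism $g:Y'\to Y$ such that $g^{-1}(C+N)\subset C'+N'$ and $C'\subset g^{-1}(C)$ as sets.
\item The extension by zero $H^i((Y,C+H,N),\bL)\to H^i((Y,C,N),\bL)$, when both triples are frames and $\bL$ is defined on $Y-C-N$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), recall the three steps in the construction of $c_\fF$ in \cite[Sec.~3]{LLZ}.
\begin{itemize}
\item The inclusion of the constants maps the cohomology of the extension by zero to the pro-Kummer \'etale cohomology of $\widehat\bL\otimes\mathbb B_\dR^{\star\text{-c}}$.
\item The Poincar\'e lemma maps this sheaf to the log de Rham complex of $\widehat\bL\otimes\mathcal O\mathbb B_{\dR,\log}^{\star\text{-c}}$.
\item The complex \eqref{eq-log} maps to the same log de Rham complex by adjunction.
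\end{itemize}
The first condition on $g$ makes it a morphism of log adic spaces. Hence it induces compatible pullback maps on $\mathbb B_\dR$, on $\mathcal O\mathbb B_{\dR,\log}$, and on log differentials. The superscript $\star\text{-c}$ denotes the kernel of restriction to the components of $C$, equipped with the log structures pulled back from $Y$. By the second condition, each component of $C'$ maps to a component of $C$. Thus $g^*$ respects these kernels. For the same reason, it respects the extensions by zero and maps $\overline E(-C)$ to $\overline E{}'(-C')$. So all three steps commute with $g^*$.

On both sides, the map in (2) is the transpose under Poincar\'e duality of the restriction
\[
H^{2d-i}((Y,N,C),\bL^\vee(d))\to H^{2d-i}((Y,N,C+H),\bL^\vee(d)).
\]
This is a pullback as in (1), with $g$ the identity. Now apply the last assertion of Theorem \ref{thm-LLZ}.
\end{proof}

\subsection{Hodge filtrations}

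\begin{lem}\label{lem-Hodge}
Suppose that $\bV$, with its filtration, underlies a polarizable variation of Hodge structure. Then $c_\fF$ carries Fontaine's filtration to Saito's Hodge filtration.
\end{lem}

\begin{proof}
The residues of $\overline E$ are nilpotent, so $\overline E_\bC$ is Deligne's canonical extension. Its graded pieces are vector bundles \cite[Cor.~3.4.22]{DLLZ}. Hence $\Fil^a\overline E=\overline E\cap j_*\Fil^a E$, where $E$ is the restriction of $\overline E$ to $Y-C-N$. This is the usual extension of the Hodge filtration. The assertion now follows from Theorem \ref{thm-LLZ} and the logarithmic comparison theorem for Hodge modules. That theorem says that \eqref{eq-log}, with this filtration, is filtered quasi-isomorphic, up to the shift by $d$, to the de Rham complex of the mixed Hodge module obtained from $\bV[d]$ by $j_*$ across $N$ and $j_!$ across $C$. See \cite[Secs.~3.10--3.12]{Sai}, where the argument proceeds one coordinate at a time, and \cite[Ch.~15]{SS}.
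\end{proof}

\section{A complex of generalized interior cohomology groups}\label{sec-complex}

Everything in this section applies to $\bQ_p$-sheaves on $X_\kb$, to complex sheaves on $X(\bC)$, and to mixed Hodge modules. We write it out for the first of these. All choices are made over $k$, so all maps are Galois equivariant.

\subsection{Concentration in one degree}

For an effective Cartier divisor $A$ on $X$, with complement $a:X-A\to X$, put $\alpha_A=Ra_*a^*$ and $\beta_A=a_!a^*$. Since $a$ is an affine open immersion, both functors are exact for the perverse $t$-structure \cite[Cor.~4.1.3]{BBD}. We say that a complex $\mathcal K$ is \emph{$(A,B)$-clean} if the canonical morphism $\beta_B\alpha_A\mathcal K\to\alpha_A\beta_B\mathcal K$ is an isomorphism. This condition depends only on the restriction of $\mathcal K$ to $X-A$.

\begin{lem}\label{lem-clean}
Let $A$ and $B$ be ample effective Cartier divisors.
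\begin{enumerate}
\item The perverse cohomology sheaves of a clean complex are clean. Kernels, cokernels, and images of morphisms between clean perverse sheaves are clean.
\item If $P$ is clean and perverse, then $H^i(X_\kb,\beta_B\alpha_AP)=0$ for $i\neq0$. Hence $T(P):=H^0(X_\kb,\beta_B\alpha_AP)$ is an exact functor of such $P$.
\item If $\mathcal K$ is clean, then $H^0(X_\kb,\beta_B\alpha_A\mathcal K)=T({}^{\mathrm p}\mathcal H^0\mathcal K)$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) holds because $\beta_B\alpha_A\to\alpha_A\beta_B$ is a morphism between $t$-exact functors. For a clean perverse sheaf $P$, we have
\[
H^i_c((X-B)_\kb,\alpha_AP)=H^i(X_\kb,\beta_B\alpha_AP)=H^i((X-A)_\kb,\beta_BP).
\]
Both $X-B$ and $X-A$ are affine. By Artin's theorem \cite[Sec.~4.1]{BBD}, the left side vanishes for $i<0$ and the right side vanishes for $i>0$. This proves (2). Assertion (3) follows from (1), (2), and the spectral sequence of the perverse truncation filtration.
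\end{proof}

\subsection{Construction of the complex}

Choose a projective resolution $\pi:Y\to X$ that is an isomorphism over $U$, such that $D=Y-U$ is a simple normal crossings divisor.

\begin{defn}
A \emph{grid} is a family $\Gamma=(A_1,\dots,A_r;B_1,\dots,B_s)$ of ample effective Cartier divisors on $X$ such that $\bigcap A_m=\bigcap B_n=\emptyset$, and such that $D+\sum\pi^*A_m+\sum\pi^*B_n$ is a reduced simple normal crossings divisor.
\end{defn}

By Bertini's theorem for base-point-free systems in characteristic zero, sufficiently many general hyperplane sections form a grid. They can be chosen transverse to any finitely many given normal crossings divisors on resolutions of $X$.

For nonempty sets of indices $I$ and $J$, put $A_I=\sum_{m\in I}A_m$ and $B_J=\sum_{n\in J}B_n$. Omitting $\pi^*$ from the notation, we have two frames
\[
\fF^!_{I,J}=(Y,\,D+B_J,\,A_I),\qquad \fF^*_{I,J}=(Y,\,B_J,\,D+A_I).
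\]
Put
\[
S_{I,J}(\bL)=H^d(\fF^*_{I,J},\bL),\qquad
T_{I,J}(\bL)=\im\bigl(H^d(\fF^!_{I,J},\bL)\to H^d(\fF^*_{I,J},\bL)\bigr).
\]
Enlarging $I$ gives a restriction map, and shrinking $J$ gives an extension by zero. We place the term indexed by $(I,J)$ in degree $|I|-|J|$ and use the \v{C}ech signs. This gives finite complexes $S^\bullet_\Gamma(\bL)\supset T^\bullet_\Gamma(\bL)$.

\begin{prop}\label{prop-complex}
There is a canonical isomorphism
\[
\IH^i(X_\kb,\bL)\cong H^{i-d}(T^\bullet_\Gamma(\bL)).
\]
If $X-U$ is the support of an effective Cartier divisor, there is also a canonical isomorphism $H^i(U_\kb,\bL)\cong H^{i-d}(S^\bullet_\Gamma(\bL))$.
\end{prop}

\begin{proof}
Let $P$ be a perverse sheaf. The \v{C}ech complexes of perverse sheaves
\begin{gather*}
0\to P\to\bigoplus_{|I|=1}\alpha_{A_I}P\to\bigoplus_{|I|=2}\alpha_{A_I}P\to\cdots,\\
\cdots\to\bigoplus_{|J|=2}\beta_{B_J}P\to\bigoplus_{|J|=1}\beta_{B_J}P\to P\to0
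\end{gather*}
are exact, because the first is contractible on each $X-A_m$ and the second on each $X-B_n$. Thus $P$ is quasi-isomorphic to the total complex of the sheaves $\beta_{B_J}\alpha_{A_I}P$. If $P$ is clean for all pairs $(A_I,B_J)$, then Lemma \ref{lem-clean}(2) gives
\begin{equation}\label{eq-Cech}
H^n(X_\kb,P)\cong H^n\Bigl(\bigoplus_{I,J}H^0(X_\kb,\beta_{B_J}\alpha_{A_I}P)\Bigr),
\end{equation}
functorially in $P$.

The complexes $j_!\bL[d]$ and $Rj_*\bL[d]$ are the direct images under $\pi$ of the corresponding complexes on $Y$. The functor $R\pi_*$ commutes with $\alpha$, and with $\beta$ because $\pi$ is proper. On $Y$, extensions across different components commute. Hence both complexes are clean for every $(A_I,B_J)$, and
\begin{align*}
H^0(X_\kb,\beta_{B_J}\alpha_{A_I}\,j_!\bL[d])&=H^d(\fF^!_{I,J},\bL),\\
H^0(X_\kb,\beta_{B_J}\alpha_{A_I}\,Rj_*\bL[d])&=H^d(\fF^*_{I,J},\bL).
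\end{align*}
The sheaf $j_{!*}(\bL[d])$ is the image of ${}^{\mathrm p}\mathcal H^0(j_!\bL[d])\to{}^{\mathrm p}\mathcal H^0(Rj_*\bL[d])$. By Lemma \ref{lem-clean}, it is clean, and its $(I,J)$-term in \eqref{eq-Cech} is $T_{I,J}(\bL)$. This proves the first assertion. Under the hypothesis of the second, $j$ is affine. Then $Rj_*\bL[d]$ is perverse, and we apply \eqref{eq-Cech} to it.
\end{proof}

\section{Comparison theorems}\label{sec-comp}

\subsection{Construction and independence of choices}\label{sec-indep}

By Theorem \ref{thm-LLZ}, the terms of $S^\bullet_\Gamma(\bL)$ and $T^\bullet_\Gamma(\bL)$ are de Rham representations, and hence so are their cohomology groups. The map defining $T_{I,J}$ and all the differentials are built from the maps in Lemma \ref{lem-funct}. Since $\bD$ is exact, the isomorphisms $c_\fF$ give isomorphisms of complexes
\begin{equation}\label{eq-cplx}
\bD(T^\bullet_\Gamma(\bL))\cong T^\bullet_\Gamma(\bV),\qquad
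\bD(S^\bullet_\Gamma(\bL))\cong S^\bullet_\Gamma(\bV).
\end{equation}
By Proposition \ref{prop-complex}, these define \eqref{eq-IH} and \eqref{eq-H}. For the latter, we first replace $X$ with a compactification of $U$ whose boundary is the support of an effective Cartier divisor. Both isomorphisms are functorial in $\bL$.

\begin{lem}\label{lem-indep}
The isomorphisms \eqref{eq-IH} and \eqref{eq-H} are independent of $\Gamma$ and $Y$. The isomorphism \eqref{eq-H} is also independent of $X$.
\end{lem}

\begin{proof}
Suppose that $\Gamma'$ is obtained from $\Gamma$ by adding divisors $A_m$. The projection onto the terms that involve only the old indices is a map from the complex for $\Gamma'$ to the complex for $\Gamma$. It is compatible with \eqref{eq-Cech}. It is also compatible with \eqref{eq-cplx}, since it is the identity or zero on each term. If instead we add divisors $B_n$, the inclusion of the old terms has the same properties. Given two grids, there is a third whose union with either of them is a grid. This proves the independence of $\Gamma$.

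Two resolutions are dominated by a third. Choose a grid that works for all three. The pullback maps identify the corresponding terms, and Lemma \ref{lem-funct}(1) gives the independence of $Y$.

For the last assertion, it suffices to compare compactifications related by a morphism $X_1\to X$, both with Cartier boundary. Choose a common resolution $Y$, and grids $\Gamma$ on $X$ and $\Gamma_1$ on $X_1$ that are jointly transverse on $Y$. Let $\Gamma_2$ be the union of $\Gamma_1$ and the pullback of $\Gamma$. Its members need not be ample, but we claim that $H^i(\fF^*_{I,J},\bL)=0$ for $i\neq d$ and for all its pairs $(I,J)$.

The variety $U-A_I$ is affine, so Artin's theorem gives the vanishing for $i>d$. The immersions of $U-A_I$ into $X$ and into $X_1$ are affine, so the direct image of $\bL[d]$ under either of them is perverse. If $J$ involves a member of $\Gamma_1$, then $X_1-B_J$ is affine. If not, then $B_J$ comes from an ample divisor on $X$, and we can compute on $X$ because $X_1\to X$ is proper. In both cases, the groups in question are the compactly supported cohomology groups of a perverse sheaf on an affine variety, shifted by $d$. This gives the vanishing for $i<d$.

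Ampleness entered the proof of \eqref{eq-Cech} only through this vanishing. So the first paragraph applies to $\Gamma_2$, and compares it with both $\Gamma$ and $\Gamma_1$.
\end{proof}

\begin{lem}\label{lem-finite}
Both isomorphisms commute with pullback along a finite surjection $f:X'\to X$ that is \'etale over $U$.
\end{lem}

\begin{proof}
Choose resolutions with a morphism $Y'\to Y$ over $f$. General hyperplane sections of $X$ form a grid, and so do their pullbacks to $X'$, which are ample because $f$ is finite. The pullback on intersection cohomology is induced by
\[
j_{!*}(\bL[d])\to j_{!*}(f_*f^*\bL[d])=f_*j'_{!*}(f^*\bL[d]),
\]
which is compatible with the analogous maps for $j_!$ and $Rj_*$. By the functoriality of \eqref{eq-Cech}, it is therefore computed by the pullback maps on the terms $T_{I,J}$. These commute with \eqref{eq-cplx}, by Lemma \ref{lem-funct}(1). The argument for ordinary cohomology is the same, with $X'$ replaced by the normalization in $f^{-1}(U)$ of a compactification with Cartier boundary.
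\end{proof}

\subsection{Hodge and weight filtrations}\label{sec-weights}

In this subsection, assume that $\bV$ underlies a polarizable variation of Hodge structure as in Theorem \ref{thm-main}.

\begin{prop}\label{prop-Hodge}
The isomorphisms \eqref{eq-IH} and \eqref{eq-H} carry Fontaine's filtration to Saito's Hodge filtration.
\end{prop}

\begin{proof}
Proposition \ref{prop-complex} presents $\IH^i(X_\kb,\bL)$ as a subquotient of the de Rham representation $S^{i-d}_\Gamma(\bL)$. By strictness, Fontaine's filtration on it is the subquotient filtration. Applied to mixed Hodge modules, the same proposition presents $\IH^i(X(\bC),\bV)$ as a subquotient of the mixed Hodge structure $S^{i-d}_\Gamma(\bV)$. By strictness again, its Hodge filtration is the subquotient filtration. The two subquotients correspond under \eqref{eq-cplx}, and the filtrations on the ambient spaces correspond by Lemma \ref{lem-Hodge}. The same argument applies to $H^i$.
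\end{proof}

To treat the weights, take $X=Y$, so that $Rj_*\bL[d]$ is perverse. We shall describe the weight filtration by kernels and images, using Beilinson's construction of unipotent nearby cycles \cite{Bei2}.

Let $f$ be an equation of $D$ on an open subset $Y^\circ\subset Y$. On $Y^\circ\cap U$, the unit $f$ defines a Kummer extension $\mathbb K_f$ of $\bQ_p$ by $\bQ_p(1)$. It is de Rham, with period $\log([f^\flat]/f)$, and its connection is the extension defined by $\pm df/f$. Put $\bJ_a=(\operatorname{Sym}^a\mathbb K_f)(-a)$, for $a\geq0$. This is a de Rham local system of rank $a+1$ that contains $\bQ_p$. The associated complex local system is the pullback under $f$ of a unipotent Jordan block on $\bC^\times$. Define
\begin{equation}\label{eq-M}
M_a(\bL)=\ker\bigl(Rj_*\bL[d]\to Rj_*(\bL\otimes\bJ_a)[d]\big/j_{!*}((\bL\otimes\bJ_a)[d])\bigr)
\end{equation}
on $Y^\circ$, and define $M_a(\bV)$ in the same way. These subsheaves do not depend on $f$: we may check this locally on $Y(\bC)$, where a unit has a logarithm. Hence they glue to perverse subsheaves on $Y$.

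\begin{lem}\label{lem-M}
We have $W_{i+a}H^i(U(\bC),\bV)=\im H^{i-d}(Y(\bC),M_a(\bV))$, for all $a\geq0$.
\end{lem}

\begin{proof}
Let $\psi$ be the perverse sheaf of unipotent nearby cycles of $\bV[d]$ along $f$, and let $\mathsf N$ be the logarithm of its monodromy. We ignore Tate twists for the moment. The quotient of $Rj_*\bV[d]$ by the intermediate extension is $\psi/\mathsf N\psi$. For $\bV\otimes\bJ_a$, the corresponding quotient is the cokernel of $\mathsf N+t$ on $\psi[t]/(t^{a+1})$, which is $\psi/\mathsf N^{a+1}\psi$. The constant subsheaf of $\bJ_a$ is spanned by $t^a$, so the map between the two quotients is $\pm\mathsf N^a$. Therefore $M_a(\bV)$ is the preimage of
\[
(\ker\mathsf N^a+\mathsf N\psi)/\mathsf N\psi\subset\psi/\mathsf N\psi.
\]
This subsheaf is the contribution of the Jordan blocks of size at most $a$.

The weight filtration on $\psi$ is the monodromy filtration centered at $d-1$ \cite[Sec.~2.11]{Sai}. So a block of size $m$ contributes to $(\psi/\mathsf N\psi)(-1)$ in weight $d+m$. Hence $M_a(\bV)=W_{d+a}(Rj_*\bV[d])$. Since $Y$ is projective, $H^{i-d}$ of this sheaf has weights at most $i+a$, while $H^{i-d}$ of the quotient by it has weights greater than $i+a$. The lemma follows from the long exact sequence.
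\end{proof}

\begin{prop}\label{prop-W}
The isomorphism \eqref{eq-H} carries the subrepresentation
\[
W_{i+a}H^i(U_\kb,\bL):=\im H^{i-d}(Y_\kb,M_a(\bL))
\]
to $W_{i+a}H^i(U(\bC),\bV)$, for all $a\geq0$.
\end{prop}

\begin{proof}
Choose a divisor $H$ such that $H$ and $H+D$ are very ample. Take a grid in which each $A_m$ is the sum of a general member of $|H|$ and a general member of $|H+D|$. Then $D$ has an equation $f$ on each $Y-A_I$. Both $j_!(\bL\otimes\bJ_a)[d]$ and $Rj_*(\bL\otimes\bJ_a)[d]$ are $(A_I,B_J)$-clean, as in the proof of Proposition \ref{prop-complex}. By Lemma \ref{lem-clean}, the sheaf $M_a(\bL)$ is clean, and its $(I,J)$-term in \eqref{eq-Cech} is
\[
\ker\bigl(S_{I,J}(\bL)\to S_{I,J}(\bL\otimes\bJ_a)\big/T_{I,J}(\bL\otimes\bJ_a)\bigr).
\]
The same formula holds for $\bV$. By Lemma \ref{lem-funct} and the functoriality of $c_\fF$ in the local system, \eqref{eq-cplx} matches these two subcomplexes. It therefore matches the images of their cohomology groups, and we conclude by Lemma \ref{lem-M}.
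\end{proof}

\subsection{General boundary monodromy}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose first that the boundary monodromy is unipotent. Then (1) was proved in Section \ref{sec-indep}, and (2) is Proposition \ref{prop-Hodge}. Since $H^i(U(\bC),\bV)$ has weights at least $i$, the existence in (3) is Proposition \ref{prop-W}. The uniqueness follows because $\bD$ is exact and faithful.

In general, the boundary monodromy is quasi-unipotent by Grothendieck's argument, since the cyclotomic character of $k$ has infinite order. Let $U'\to U$ be a finite \'etale Galois cover, with group $\Delta$, that trivializes a lattice in $\bL$ modulo $p^2$. On $U'$, the boundary monodromy is unipotent. Let $X'$ be the normalization of $X$ in $U'$. Each of the four cohomology groups in \eqref{eq-IH} and \eqref{eq-H} is the space of $\Delta$-invariants in its analogue for $(X',U')$, compatibly with Galois actions and mixed Hodge structures. By Lemma \ref{lem-finite}, the isomorphisms for $(X',U')$ are $\Delta$-equivariant, and we take invariants. Any two such covers are dominated by a third. So the same lemma shows that the result is independent of $U'$ and has the stated functorialities.
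\end{proof}

\section{Cohomology of Shimura varieties and Hodge--Tate weights}\label{sec-Sh}

\subsection{Comparison isomorphisms}

We use the notation of \cite[Sec.~6]{LLZ}. Let $(G,\mathsf X)$ be a Shimura datum, let $K\subset G(\mathbb A_f)$ be a neat open compact subgroup, and let $\Sh^{\min}_K$ be the minimal compactification of the canonical model $\Sh_K$. An algebraic representation $V$ of $G^c$ defines an \'etale $\overline{\bQ}_p$-local system $V_p$. It also defines a complex local system $V_\bC$, which underlies a polarizable complex variation of Hodge structure. Let $k\subset\overline{\bQ}_p$ be a finite extension of $\bQ_p$ that contains the image of the reflex field under $\iota^{-1}$, and over which $V$ has a model.

\begin{thm}\label{thm-Sh}
There are canonical filtered isomorphisms
\begin{align*}
\IH^i(\Sh^{\min}_{K,\kb},V_p)\otimes_{\overline{\bQ}_p}B_\dR&\cong
\IH^i(\Sh^{\min}_K(\bC),V_\bC)\otimes_{\bC,\iota^{-1}}B_\dR,\\
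\gr^W_mH^i(\Sh_{K,\kb},V_p)\otimes_{\overline{\bQ}_p}B_\dR&\cong
\gr^W_mH^i(\Sh_K(\bC),V_\bC)\otimes_{\bC,\iota^{-1}}B_\dR,
\end{align*}
where the complex cohomology groups carry Saito's Hodge filtration. They are Hecke equivariant, and they are $\Gal(\kb/k)$-equivariant for canonical $k$-structures on those groups. The Galois-stable filtration $W$ on $H^i(\Sh_{K,\kb},V_p)$ corresponds to the weight filtration under the comparison of \'etale and singular cohomology as well.
\end{thm}

\begin{proof}
Regard a model of $V$ over $k$ as a representation over $\bQ_p$, and let $\bL$ be the resulting $\bQ_p$-local system. By \cite[Thm.~5.3.1]{DLLZ}, it is de Rham, and $D^{\mathrm{alg}}_\dR(\bL)\otimes_{k,\iota}\bC$ is the automorphic filtered connection attached to this representation, compatibly with the action of $G(\mathbb A_f)$. So all parts of Theorem \ref{thm-main} apply. The isomorphisms there are linear for the coefficient field $k$, by functoriality. Pushing out along the multiplication $k\otimes_{\bQ_p}k\to k$ gives the stated isomorphisms.

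The transition maps and the translations by $G(\mathbb A_f)$ in the tower $(\Sh^{\min}_K)_K$ are finite, and they are \'etale over the open Shimura varieties. By Theorem \ref{thm-main}(1), our isomorphisms induce $G(\mathbb A_f)$-equivariant isomorphisms on the direct limits over $K$. Taking $K$-invariants gives the Hecke equivariance.

For the last assertion, we may shrink $K$ so that the boundary monodromy is unipotent. The comparison of \'etale and singular cohomology identifies $V_p$ with $V_\bC$ and commutes with the construction \eqref{eq-M}. Now apply Lemma \ref{lem-M} and the definition of $W$ in Proposition \ref{prop-W}.
\end{proof}

\begin{cor}
In each generalized Hecke eigenspace of $\gr^W_mH^i(\Sh_{K,\kb},V_p)$, the Hodge--Tate weight $a$ has multiplicity equal to the Hodge number $h^{a,m-a}$ of the same eigenspace in $H^i(\Sh_K(\bC),V_\bC)$.
\end{cor}

\begin{proof}
Take $\gr^0$ in the second isomorphism of Theorem \ref{thm-Sh}.
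\end{proof}

\subsection{Hodge--Tate weights and the discrete spectrum}

Fix $h\in\mathsf X$, with stabilizer $K_\infty\subset G(\mathbb R)$. Let $\mathfrak p\subset\mathfrak g$ be the parabolic subalgebra defined by the Hodge cocharacter of $h$, and let $H$ be the corresponding coweight. Let $M^c$ be the Levi subgroup of $G^c$ that centralizes it, and let $\mathrm W^{M^c}$ be the set of minimal length coset representatives in the Weyl group. We denote by $V_\lambda$ and $W_\nu$ the irreducible representations of $G^c$ and $M^c$ with highest weights $\lambda$ and $\nu$. Let $m_{\mathrm{disc}}(\pi)$ be the multiplicity of $\pi$ in the discrete spectrum modulo the center, where the central character at infinity cancels that of $V$.

\begin{proof}[Proof of Theorem \ref{thm-intro-Sh}]
The displayed isomorphism is $\gr^0$ of the first isomorphism in Theorem \ref{thm-Sh}. It remains to compute its right side.

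By Zucker's conjecture, proved in \cite{Loo88, SaSt}, the intersection cohomology is Hecke-equivariantly isomorphic to the $L^2$-cohomology. By \cite{Loo25}, this isomorphism carries Saito's Hodge decomposition to the decomposition by types of $L^2$ harmonic forms. By \cite{BC}, we have
\[
H^i_{(2)}(\Sh_K(\bC),V_\bC)\cong\bigoplus_\pi
\bigl(H^i(\mathfrak g,K_\infty;\pi_\infty\otimes V)\otimes\pi_f^K\bigr)^{\oplus m_{\mathrm{disc}}(\pi)},
\]
where the harmonic forms correspond to the harmonic $(\mathfrak g,K_\infty)$-cochains. In particular, this decomposition respects types. Finally, for $\pi_\infty$ unitary modulo the center, the dual BGG decomposition of harmonic cochains \cite{Fal, Zuc} gives
\[
\gr_F^aH^i(\mathfrak g,K_\infty;\pi_\infty\otimes V_\lambda^\vee)\cong
\bigoplus_{\substack{w\in\mathrm W^{M^c}\\(w\cdot\lambda)(H)=-a}}
H^{i-l(w)}(\mathfrak p,K_\infty;\pi_\infty\otimes W^\vee_{w\cdot\lambda}).
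\]
Taking the $\pi_f$-multiplicity space proves the formula.
\end{proof}

\begin{rk}
When $\lambda$ is regular, only the middle degree contributes, and we recover the Hodge--Tate weights found in \cite[Sec.~6.3]{LLZ}. For other $\lambda$, the formula also accounts for residual and nontempered representations, including classes that vanish in $H^i(\Sh_K(\bC),V_\bC)$.
\end{rk}

\end{document}
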